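\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\title{Products of General Linear Series on Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given two general linear series on a general curve,
how many of the products of their sections are linearly independent?
We prove that the multiplication map is injective or surjective,
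for all dimensions and degrees allowed by the Brill--Noether theorem.
(If both Brill--Noether numbers vanish, there are finitely many pairs,
and we prove that each series has a partner with this property.)
This is the maximal rank theorem in bidegree $(1,1)$
for curves in $\bP^r\times\bP^s$.
Together with Larson's theorem for a single series,
it determines the multidegrees in which general curves
in products of projective spaces always have maximal rank.
We also prove maximal rank in every multidegree
for general projectively normal series,
at most one of which has Brill--Noether number zero.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $C$ be a general smooth complex projective curve of genus $g$.
Let $V\subset H^0(L)$ be a $g^r_d$ on $C$
and let $W\subset H^0(M)$ be a $g^s_e$, with $r,s\geq 1$.
The series may be special, and they need not be complete.
We write
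\[
a=r+1,\qquad b=s+1,\qquad \alpha=g-d+r,\qquad \beta=g-e+s.
\]
Such series exist exactly when the Brill--Noether numbers
\[
\rho_1=g-a\alpha \qquad\text{and}\qquad \rho_2=g-b\beta
\]
are non-negative.
Our subject is the multiplication map
\[
\mu: V\otimes W\longrightarrow H^0(L\otimes M),
\]
whose kernel consists of the bilinear forms
vanishing on the image of $C$ in $\bP^r\times\bP^s$.
The Euler characteristic of $L\otimes M$ is
\[
\chi=d+e+1-g=g-1+a+b-\alpha-\beta,
\]
and we call $\min\{ab,\chi\}$ the \emph{expected rank} of $\mu$.
As usual, a linear map has \emph{maximal rank}
if it is injective or surjective.

Our main result is Theorem \ref{main}.
It says that if $\rho_1+\rho_2>0$, then for a general pair $(V,W)$
the map $\mu$ has maximal rank, and its rank is the expected one.
Thus the curve satisfies exactly
\[
\max\{0,\; rs+\alpha+\beta-g\}
\]
independent bilinear equations.
If $\rho_1=\rho_2=0$ there are only finitely many pairs,
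and some of them may fail to have maximal rank.
In that case we show that for every $V$
there is a $W$ for which $\mu$ has maximal rank.

The corresponding question for the powers of one series
is the Maximal Rank Conjecture.
It was proved for quadrics by Ballico \cite{ballico}
and by Jensen and Payne \cite{JP},
and in general by Larson \cite{larsonMRC}.
For two series the answer has been known under additional hypotheses.
For complete series of large degree, $\mu$ is surjective
by a theorem of Mumford \cite{mumford}.
Green's $H^0$-lemma \cite{green} gives surjectivity for complete $W$
when $h^1(M\otimes L^{-1})\leq r-1$, which requires $e-d\geq g-r$.
Gieseker's theorem \cite{gieseker} gives injectivity
when $L\otimes M=K_C$, and therefore whenever $L\otimes M$ is special
\cite{beauville}.
When one of the series is complete and non-special,
maximal rank follows from Larson's interpolation theorem
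for restricted tangent bundles \cite{larsonT}.
To our knowledge the question was open in general,
and in particular for two special series.
For example, none of these results applies to two general $g^{10}_{101}$'s
on a general curve of genus $100$, for which we find that $\mu$ is surjective.

The tools that we use are standard.
Attaching lines to a curve goes back to
Hirschowitz \cite{hirschowitz} and Sernesi \cite{sernesi}.
The study of products by their orders of vanishing on a degenerate curve
is due to Eisenbud and Harris \cite{EHpetri},
and was carried out on chains of elliptic curves by Welters \cite{welters}.
Our distinguished sections and our criterion for independence
are versions of those of Jensen and Payne \cite{JP}
and of Liu, Osserman, Teixidor i Bigas and Zhang \cite{LOTZ}.
The new points are a reduction to the case $\rho_2=0$,
and the choice in that case of two limit series and of a set of products
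whose independence can be read off from the orders of vanishing alone.

Section 1 recalls what we need from Brill--Noether theory.
Section 2 shows that raising a degree or the genus by one
raises the rank, unless $\mu$ is already injective;
this gives the reduction.
Section 3 describes the degeneration,
and Section 4 produces the independent products.
The main theorem is deduced in Section 5.
Section 6 deals with other multidegrees.
We show there that $(1,1)$ is the only mixed multidegree
in which maximal rank holds without restrictions on the series,
and we treat all multidegrees for projectively normal series.

\section{Basic Facts}

The \emph{Petri map} of a series $V\subset H^0(L)$ is the multiplication
\[
V\otimes H^0(K_C\otimes L^{-1})\longrightarrow H^0(K_C).
\]
We call the series \emph{unobstructed} if this map is injective.
In any family of smooth curves, the relative scheme of linear series
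is smooth over the base at an unobstructed series \cite[Chapter XXI]{ACG}.
A \emph{Petri curve} is a smooth curve on which every series is unobstructed.
We use the following results of Brill--Noether theory.

\begin{theorem}\label{BN}
Let $\rho=g-(r+1)(g-d+r)$.
\begin{itemize}
\item[(a)] A general curve of genus $g$ is a Petri curve \cite{gieseker}.
\item[(b)] On a Petri curve, $G^r_d(C)$ is empty if $\rho<0$,
and is non-empty and smooth of pure dimension $\rho$ if $\rho\geq0$
\cite[Chapter V]{ACGH}.
It is irreducible if $\rho>0$ \cite{FL}.
\item[(c)] If $\rho=0$, monodromy acts transitively
on the $g^r_d$'s of a general curve \cite{EHmonodromy}.
\end{itemize}
\end{theorem}

A \emph{type} is a collection of integers $\tau=(g;a,\alpha;b,\beta)$
with $g\geq0$, $a,b\geq2$, and $\rho_1,\rho_2\geq0$.
The integers $\alpha$ and $\beta$ may be negative.
A type determines $r$, $d$, $s$, $e$ and $\chi$
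by the formulas of the Introduction.

\begin{lemma}\label{numerics}
Let $\tau$ be a type.
\begin{itemize}
\item[(a)] If $g<ab$, then $d+e\geq 2g$.
\item[(b)] If $g\geq ab$ and $\rho_1+\rho_2>0$, then $\chi\geq ab$.
\end{itemize}
\end{lemma}

\begin{proof}
If $g<ab$ then $\alpha\leq b-1$ and $\beta\leq a-1$, so that
\[
d+e=2g-2+a+b-\alpha-\beta\geq 2g.
\]
For (b), substitute $\alpha=(g-\rho_1)/a$ and $\beta=(g-\rho_2)/b$ to get
\[
ab-\chi=1-(g-ab)\Bigl(1-\frac1a-\frac1b\Bigr)-\frac{\rho_1}{a}-\frac{\rho_2}{b}.
\]
The right side is less than $1$, and the left side is an integer.
\end{proof}

The next lemma shows that a lower bound for the rank is all that we need.
It rests on an observation of Beauville \cite[Lemma 1]{beauville}.

\begin{lemma}\label{lower}
If $C$ is a Petri curve and $\rank\mu\geq\min\{ab,\chi\}$,
then $\mu$ has maximal rank.
\end{lemma}

\begin{proof}
If $L\otimes M$ is non-special, the target of $\mu$ has dimension $\chi$
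and there is nothing to prove.
Otherwise, multiplication by a non-zero section of
$K_C\otimes L^{-1}\otimes M^{-1}$
embeds $W$ in $H^0(K_C\otimes L^{-1})$.
It therefore embeds the kernel of $\mu$ in the kernel of the Petri map of $V$,
which is zero.
\end{proof}

\begin{definition}
A type is \emph{good} if some smooth curve of genus $g$
carries an unobstructed $g^r_d$ and an unobstructed $g^s_e$
for which $\rank\mu\geq\min\{ab,\chi\}$.
\end{definition}

\begin{lemma}\label{general}
Let $\tau$ be a good type, and let $C$ be a general curve of genus $g$.
\begin{itemize}
\item[(a)] If $\rho_1+\rho_2>0$, then $\rank\mu\geq\min\{ab,\chi\}$
on a dense open subset of $G^r_d(C)\times G^s_e(C)$.
\item[(b)] If $\rho_1=\rho_2=0$, then for every $V\in G^r_d(C)$
there is a $W\in G^s_e(C)$ with $\rank\mu\geq\min\{ab,\chi\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ be the open substack of Petri curves in $\cM_g$
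(in $\cM_{0,3}$ or $\cM_{1,1}$ if $g\leq1$).
Let $\cG_1$ and $\cG_2$ be the relative spaces of $g^r_d$'s and $g^s_e$'s over $U$.
By Theorem \ref{BN} they are irreducible, and smooth and proper over $U$.
The inequality on the rank defines an open subset $\Omega$ of $\cG_1\times_U\cG_2$.
It is non-empty, because a pair of unobstructed series
deforms to all nearby curves.

In case (a) we may assume that $\rho_2>0$.
Then $\cG_1\times_U\cG_2$ is smooth over $\cG_1$ with irreducible fibres,
so it is irreducible.
The complement of $\Omega$ therefore meets the general fibre over $U$
in dimension less than $\rho_1+\rho_2$, as required.
In case (b), the image of $\Omega$ in $\cG_1$ is open and dense,
and so it contains the general fibre of the finite map $\cG_1\to U$.
\end{proof}

\section{Raising the Degree and the Genus}

\begin{proposition}\label{raise}
If $(g;a,\alpha;b,\beta)$ is good, then so are
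\[
(g;a,\alpha-1;b,\beta),\qquad (g;a,\alpha;b,\beta-1),
\qquad\text{and}\qquad (g+1;a,\alpha;b,\beta).
\]
\end{proposition}

\begin{proof}
The degrees of the three new types are
$(d+1,e)$, $(d,e+1)$ and $(d+1,e+1)$,
and in each case $\chi$ increases by one.
By symmetry we need only treat the first and the third.

Choose a Petri curve $C$ and a pair $(V,W)$ as in Lemma \ref{general}.
The $g^r_d$'s with a base point form a family of dimension at most
$\rho_1-a+1<\rho_1$, and similarly for the $g^s_e$'s.
We may therefore assume that $V$ and $W$ define a morphism
\[
F=(f,h):C\longrightarrow Z=\bP^r\times\bP^s.
\]
By the Euler sequence, $H^1(f^*T_{\bP^r})$ is dual to
the kernel of the Petri map of $V$, and likewise for $h$.
Thus the two series are unobstructed if and only if $H^1(F^*T_Z)=0$.

Fix a non-zero bilinear form $B$,
taking it in the kernel of $\mu$ if that kernel is not zero.
We extend $F$ to a map $F'=(f',h')$ from a nodal curve $C'=C\cup R$,
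on which $B$ does not vanish identically.

For the first type, choose $x\in C$ and $z\in\bP^r$
with $z\neq f(x)$ and $B(z,h(x))\neq0$.
This is possible because $h(C)$ spans $\bP^s$.
Let $R$ be the line $\overline{f(x)z}\times\{h(x)\}$,
attached to $C$ at $x$, and put $D=x$.

For the third type, choose $x,y\in C$ with
$f(x)\neq f(y)$, $h(x)\neq h(y)$, and $B(f(x),h(y))\neq0$.
This is possible because $f(C)$ and $h(C)$ both span.
Let $R$ be the union of the two lines
\[
\{f(x)\}\times\overline{h(x)h(y)}
\qquad\text{and}\qquad
\overline{f(x)f(y)}\times\{h(y)\},
\]
which meet at $(f(x),h(y))$.
Attach the first line to $C$ at $x$ and the second at $y$, and put $D=x+y$.

In both cases $C'$ and $F'$ have the genus and the degrees of the new type.
The bundles $f'^*\cO(1)|_R(-D)$ and $h'^*\cO(1)|_R(-D)$
have degrees $0$ and $-1$ in the first case,
and bidegrees $(-1,0)$ and $(0,-1)$ in the second.
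None of them has an $H^1$.
Since $F'^*T_Z|_R(-D)$ is a quotient of a sum of these bundles, the sequence
\[
0\to F'^*T_Z|_R(-D)\to F'^*T_Z\to F^*T_Z\to0
\]
shows that $H^1(F'^*T_Z)=0$.
Hence $F'$ extends, after an \'etale base change,
to a one-parameter smoothing of $C'$.

On a general fibre of the smoothing, the maps to the two factors
are non-degenerate, and the pull-back of $T_Z$ has no $H^1$.
So they are given by two unobstructed series of the new type.
Bilinear forms which are independent on $C'$ remain independent on this fibre.
By the choice of $B$, the rank of the new multiplication map is at least
\[
\min\{ab,\rank\mu+1\}\geq\min\{ab,\chi+1\}.\qedhere
\]
\end{proof}

\begin{corollary}\label{reduction}
If all types with $g=b\beta$, $\beta\geq1$ and $\alpha\geq0$ are good,
then every type is good.
\end{corollary}

\begin{proof}
By the first two operations of Proposition \ref{raise},
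it suffices to treat the types with $\alpha,\beta\geq0$.
By the third we may assume that $g=\max\{a\alpha,b\beta\}$,
and by symmetry that $g=b\beta$.
If $\beta=0$, then $g=\alpha=0$.
The series are then complete series on $\bP^1$,
and $\mu$ has rank $a+b-1=\chi$.
\end{proof}

\section{The Degeneration of the Curve}

Assume that $g\geq2$.
Let $X=E_1\cup\dots\cup E_g$ be a chain of elliptic curves,
where $E_k$ carries two points $P_k$ and $Q_k$ whose difference is not torsion,
and $Q_k$ is identified with $P_{k+1}$ for $k<g$.
Fix a smoothing $\cX$ of $X$ over $\bC[[t]]$,
whose total space is regular and whose geometric generic fibre is a Petri curve.
A general arc in the versal deformation space of $X$ has these properties.

We first recall how to write down limit series on $X$.
Let $\alpha\geq0$ and $a\alpha\leq g$, and put $d=g+a-1-\alpha$.
A \emph{word} is a sequence of length $g$
in which each of the letters $1,\dots,a$ occurs $\alpha$ times,
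the other places being blank, such that
\[
\nu_1(k)\geq\nu_2(k)\geq\dots\geq\nu_a(k)\qquad\text{for all } k.
\]
Here $\nu_i(k)$ is the number of times that $i$ occurs in the first $k$ places.
For $0\leq k\leq g$ put
\begin{equation}\label{x}
x_i(k)=i-1+k-\nu_i(k).
\end{equation}
These integers are strictly increasing in $i$ and non-decreasing in $k$,
with $x_i(0)=i-1$ and $x_i(g)=d-a+i$.
We have $x_i(k)=x_i(k-1)$ if the $k$-th letter is $i$,
and $x_i(k)=x_i(k-1)+1$ otherwise.

If the $k$-th letter is $n$, let
\[
L_k=\cO_{E_k}\bigl(x_n(k)P_k+(d-x_n(k))Q_k\bigr).
\]
If the $k$-th place is blank,
let $L_k$ be a general line bundle of degree $d$ on $E_k$.

For every $i$, the bundle $L_k$ has a section $s_{i,k}$ with
\[
\ord_{P_k}s_{i,k}=x_i(k-1)\qquad\text{and}\qquad\ord_{Q_k}s_{i,k}=d-x_i(k).
\]
This is clear if $i$ is the $k$-th letter.
Otherwise the two orders add up to $d-1$,
so some section has at least these orders,
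and we must check that its remaining zero is neither $P_k$ nor $Q_k$.
At a blank place this holds because $L_k$ is general.
If the $k$-th letter is $n\neq i$, then, as $P_k-Q_k$ is not torsion,
a further zero at $P_k$ would give $x_i(k)=x_n(k)$,
and a further zero at $Q_k$ would give $x_i(k-1)=x_n(k-1)$.
Both are impossible.

Let $V_k$ be the span of $s_{1,k},\dots,s_{a,k}$.
The orders of these sections increase with $i$ at $P_k$ and decrease at $Q_k$.
Consequently every non-zero $\sigma\in V_k$ satisfies
\begin{equation}\label{opposite}
\begin{aligned}
\ord_{P_k}\sigma\geq x_i(k-1)&\quad\Longrightarrow\quad
d-\ord_{Q_k}\sigma\geq x_i(k),\\
d-\ord_{Q_k}\sigma\leq x_i(k)&\quad\Longrightarrow\quad
\ord_{P_k}\sigma\leq x_i(k-1).
\end{aligned}
\end{equation}
Indeed, $\sigma$ lies in the span of $s_{i,k},\dots,s_{a,k}$ in the first case,
and in the span of $s_{1,k},\dots,s_{i,k}$ in the second.

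The pairs $(L_k,V_k)$ are the aspects of a refined limit $g^r_d$ on $X$.
Since no $P_k-Q_k$ is torsion, the variety of refined limit $g^r_d$'s on $X$
has the expected dimension $g-a\alpha$ \cite[Section 2]{osserman}.
Under this hypothesis the smoothing theorem of Eisenbud and Harris
\cite[Theorems 3.3 and 3.4]{EHlimit} applies:
after a finite base change, each refined limit $g^r_d$ on $X$
is the limit of a $g^r_d$ on the generic fibre of $\cX$.
Let $V\subset H^0(L)$ be a series obtained in this way from our word,
after the base change $t=\pi^N$.
We are free to replace $N$ by a multiple,
so two words may be treated on the same family.

Next we follow individual sections along the chain.
Let $\cY$ be the minimal resolution of the family after base change.
Its special fibre is the chain obtained by inserting $N-1$ rational curves
at each node of $X$.
For a component $Y$ of this chain,
let $L_Y$ be an extension of $L$ to $\cY$
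which has degree $d$ on $Y$ and degree $0$ on the other components.
We choose the extensions so that, if $Y'$ is the component following $Y$,
then $L_{Y'}=L_Y(-dT)$, where $T$ is the sum of all the components after $Y$.

For a non-zero section $\sigma$ of $L$,
let $v_Y(\sigma)$ be its order along $Y$ as a rational section of $L_Y$.
Let $\sigma_Y$ be the restriction of $\pi^{-v_Y(\sigma)}\sigma$ to $Y$;
it is a non-zero regular section of $L_Y|_Y$.
When $Y=E_k$ we write $v_k(\sigma)$ and $\sigma_k$.
By the definition of the limit series, $\sigma_k\in V_k$ if $\sigma\in V$.
Finally put
\[
m_k(\sigma)=\frac{v_k(\sigma)-v_{k+1}(\sigma)}{N},\qquad 1\leq k\leq g-1.
\]
These numbers do not change when $\sigma$ is multiplied by
a non-zero element of $\bC((\pi))$.
The same definitions apply to any line bundle on the generic fibre.
For a tensor product we use the tensor products of the chosen extensions;
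then $v_k$ and $m_k$ are additive, and $\sigma\mapsto\sigma_k$ is multiplicative.

\begin{lemma}\label{sandwich}
For $1\leq k\leq g-1$ we have
\[
d-\ord_{Q_k}\sigma_k\;\leq\; m_k(\sigma)\;\leq\;\ord_{P_{k+1}}\sigma_{k+1}.
\]
\end{lemma}

\begin{proof}
Let $Y$ and $Y'$ be consecutive components, meeting at $q$.
Write the divisor of $\sigma$, as a rational section of $L_Y$,
in the form $H+\sum_A c_AA$.
Here $A$ runs over the components of the special fibre,
and $H$ is effective and horizontal.
Then $v_Y(\sigma)-v_{Y'}(\sigma)=d+c_Y-c_{Y'}$, while
\begin{align*}
\ord_q\sigma_Y&=(H\cdot Y)_q+c_{Y'}-c_Y,\\
\ord_q\sigma_{Y'}&=(H\cdot Y')_q+d+c_Y-c_{Y'}.
\end{align*}
Hence
\[
d-\ord_q\sigma_Y\leq v_Y(\sigma)-v_{Y'}(\sigma)\leq\ord_q\sigma_{Y'}.
\]
On an inserted rational curve $A$,
the orders of $\sigma_A$ at the two nodes add up to at most $d$.
It follows that each of the $N$ successive differences
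$v_Y(\sigma)-v_{Y'}(\sigma)$ between $E_k$ and $E_{k+1}$
satisfies the stated bounds.
Their average is $m_k(\sigma)$.
\end{proof}

\begin{lemma}\label{adapted}
There are non-zero sections $\varphi_1,\dots,\varphi_a\in V$ such that
\[
m_k(\varphi_i)=x_i(k)\quad(1\leq k<g),\qquad
\ord_{P_k}(\varphi_i)_k=x_i(k-1)\quad(1\leq k\leq g).
\]
\end{lemma}

\begin{proof}
Choose rational points $P$ and $Q$ of the generic fibre
which specialize to $P_1$ and $Q_g$.
Since $\dim V=a$, there is a non-zero $\varphi_i\in V$
vanishing to order at least $i-1$ at $P$ and at least $a-i$ at $Q$.
Then
\[
\ord_{P_1}(\varphi_i)_1\geq x_i(0)
\qquad\text{and}\qquad
d-\ord_{Q_g}(\varphi_i)_g\leq x_i(g).
\]
Starting from $E_1$, apply alternately the first line of (\ref{opposite})
and Lemma \ref{sandwich}.
This gives $m_k(\varphi_i)\geq x_i(k)$
and $\ord_{P_k}(\varphi_i)_k\geq x_i(k-1)$ for all $k$.
Starting from $E_g$ and using the second line of (\ref{opposite}),
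we obtain the reverse inequalities.
\end{proof}

\section{The Independence of the Products}

We begin with a criterion for sections of one line bundle on the generic fibre.

\begin{lemma}\label{criterion}
Let $S$ be a finite family of non-zero sections.
Suppose given numbers $c_1,\dots,c_{g-1}$,
and for each $u\in S$ an index $k(u)\in\{1,\dots,g\}$, such that:
\begin{itemize}
\item[(i)] $m_k(u)>c_k$ for $1\leq k<k(u)$,
and $m_k(u)\leq c_k$ for $k(u)\leq k<g$;
\item[(ii)] for each $k$, the sections $u_k$ with $k(u)=k$
are linearly independent on $E_k$.
\end{itemize}
Then $S$ is linearly independent over $\bC((\pi))$.
\end{lemma}

\begin{proof}
Suppose that $\sum\lambda_uu=0$,
where the sum is over a non-empty part of $S$ and every $\lambda_u$ is non-zero.
For the sections which occur, put
\[
w_k(u)=\frac{v_k(\lambda_uu)}{N}+c_1+\dots+c_{k-1}.
\]
Then $w_{k+1}(u)-w_k(u)=c_k-m_k(u)$.
By (i), $k(u)$ is the first index at which $w_k(u)$ takes its least value.

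Let $w$ be the least of all the numbers $w_k(u)$,
and let $k$ be the first index at which it is attained for some $u$.
Every $u$ with $w_k(u)=w$ then has $k(u)=k$.
These are exactly the terms of the relation of least order along $E_k$.
Dividing by the appropriate power of $\pi$ and restricting to $E_k$,
we get a non-trivial relation among the corresponding $u_k$.
This contradicts (ii).
\end{proof}

\begin{proposition}\label{core}
Every type with $g=b\beta$, $\beta\geq1$ and $\alpha\geq0$ is good.
\end{proposition}

\begin{proof}
Since $g\geq b\geq 2$, the constructions of Section 3 apply.
Let $V$ be a $g^r_d$ obtained from the word
\[
1,2,\dots,a,\;\;1,2,\dots,a,\;\;\dots,\;\;1,2,\dots,a,
\]
with $\alpha$ repetitions, followed by $g-a\alpha$ blanks.
Let $W$ be a $g^s_e$ on the same generic fibre, obtained from the word
\[
\underbrace{1,\dots,1}_{\beta},\;\;\underbrace{2,\dots,2}_{\beta},\;\;\dots,\;\;
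\underbrace{b,\dots,b}_{\beta}.
\]
Let $\varphi_i\in V$ and $\psi_j\in W$ be the sections of Lemma \ref{adapted}.
We keep the notation $\nu_i(k)$ and $x_i(k)$ for the first word,
and write $y_j(k)$ for the numbers (\ref{x}) of the second.
The \emph{$l$-th block} is the set of indices
$k=(l-1)\beta+p$ with $1\leq p\leq\beta$.

Put
\[
\delta_i(k)=x_i(k)-x_1(k)=i-1+\nu_1(k)-\nu_i(k).
\]
In the first word $\nu_1(k)-\nu_i(k)$ is always $0$ or $1$, so that
\begin{equation}\label{delta}
\delta_i(k)\in\{i-1,\,i\}.
\end{equation}
For $k=(l-1)\beta+p<g$ in the $l$-th block we have
\[
y_j(k)=
\begin{cases}
k+j-1 & \text{if } j>l,\\
k+l-1-p & \text{if } j=l,\\
k+j-1-\beta & \text{if } j<l.
\end{cases}
\]
Define $c_k=x_1(k)+k+l-1$.
Since $m_k(\varphi_i\psi_j)=x_i(k)+y_j(k)$, we find
\begin{equation}\label{table}
m_k(\varphi_i\psi_j)-c_k=
\begin{cases}
\delta_i(k)+(j-l) & \text{if } j>l,\\
\delta_i(k)-p & \text{if } j=l,\\
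\delta_i(k)-\beta-(l-j) & \text{if } j<l.
\end{cases}
\end{equation}

Let $S$ consist of all the products $\varphi_i\psi_b$,
together with the products $\varphi_i\psi_j$
for which $j<b$ and $\delta_i(j\beta)\leq\beta$.
We claim that $S$ satisfies the hypotheses of Lemma \ref{criterion}.

Fix $u=\varphi_i\psi_j$ in $S$, and consider (\ref{table}) as a function of $k$.
Before the $j$-th block it is positive.
Within the $j$-th block it is non-increasing,
because at each step $p$ increases by one
while, by (\ref{delta}), $\delta_i$ increases by at most one.
If $j<b$, it is at most $0$ at the end of the $j$-th block,
by the definition of $S$.
In that case (\ref{delta}) also gives $\delta_i(k)\leq\beta+1$ for every $k$,
so it is at most $0$ in all the later blocks.

Let $k(u)$ be the first index at which (\ref{table}) is at most $0$,
and let $k(u)=g$ if there is none; the latter can happen only for $j=b$.
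We have shown that (i) holds, and that $k(u)$ lies in the $j$-th block.
Hence the products with a given value $k$ of $k(u)$
all have the same factor $\psi_j$.
By Lemma \ref{adapted}, their restrictions to $E_k$
have distinct orders at $P_k$, which gives (ii).
Therefore $\rank\mu\geq|S|$.

It remains to count $S$.
If $\beta\geq a$, then $\delta_i(k)\leq\beta$ for all $i$ and $k$, and $|S|=ab$.

Suppose that $\beta<a$, and let $j<b$.
By (\ref{delta}), $S$ contains $\varphi_i\psi_j$ for all $i\leq\beta$.
It also contains $\varphi_{\beta+1}\psi_j$,
unless $\nu_1(j\beta)>\nu_{\beta+1}(j\beta)$.
In the first word, each letter $1$ is followed $\beta$ places later
by the letter $\beta+1$.
So the last inequality forces a letter $1$ to occur in the $j$-th block,
and this happens for at most $\alpha$ values of $j$.
Thus
\[
|S|\geq a+(b-1)(\beta+1)-\alpha=g-1+a+b-\alpha-\beta=\chi.
\]

In both cases $\rank\mu\geq\min\{ab,\chi\}$ on the geometric generic fibre.
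This fibre is a Petri curve, so $V$ and $W$ are unobstructed.
It is defined over the algebraic closure of $\bC((t))$,
which is isomorphic to $\bC$ as a field.
Hence the type is good.
\end{proof}

\section{The Rank of the Multiplication Map}

\begin{theorem}\label{main}
Let $C$ be a general curve of genus $g\geq0$.
Let $r,s\geq1$ and $d,e$ be integers such that
\[
\rho_1=g-(r+1)(g-d+r)\geq0,\qquad \rho_2=g-(s+1)(g-e+s)\geq0.
\]
\begin{itemize}
\item[(a)] If $\rho_1+\rho_2>0$, then for all $(V,W)$
in a dense open subset of $G^r_d(C)\times G^s_e(C)$,
the map $\mu:V\otimes W\to H^0(L\otimes M)$ has maximal rank, and
\[
\rank\mu=\min\{(r+1)(s+1),\;d+e+1-g\}.
\]
\item[(b)] If $\rho_1=\rho_2=0$, then for every $V\in G^r_d(C)$
there is a $W\in G^s_e(C)$ for which $\mu$ has maximal rank.
\end{itemize}
\end{theorem}

\begin{proof}
By Corollary \ref{reduction} and Proposition \ref{core}, every type is good.
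Lemma \ref{general} then gives pairs with $\rank\mu\geq\min\{ab,\chi\}$,
and these have maximal rank by Lemma \ref{lower}.

It remains to see that equality holds in case (a).
This is clear if $\chi\geq ab$.
If $\chi<ab$, then Lemma \ref{numerics} gives first $g<ab$ and then $d+e\geq2g$.
So $h^0(L\otimes M)=\chi$, and the rank is $\chi$.
\end{proof}

In case (b) one cannot take $W$ to be arbitrary.
For instance, if $g=9$ and $V=W$ is a $g^2_8$,
then $\mu$ has rank at most $6$,
while its source has dimension $9$ and its target has dimension at least $8$.
We have not determined which of the pairs with $W\neq V$ have maximal rank.

\section{The Classification of Multidegrees}

Let $V_t\subset H^0(L_t)$ be a $g^{r_t}_{d_t}$ on $C$, for $t=1,\dots,n$,
with Brill--Noether number $\rho_t\geq0$.
For a multidegree $\mathbf m=(m_1,\dots,m_n)$ with non-negative entries,
the restriction of forms from $\bP^{r_1}\times\dots\times\bP^{r_n}$ to $C$
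is the map
\[
\mu_{\mathbf m}:\Sym^{m_1}V_1\otimes\dots\otimes\Sym^{m_n}V_n
\longrightarrow H^0(L_1^{m_1}\otimes\dots\otimes L_n^{m_n}).
\]
Larson's theorem \cite{larsonMRC} states that
for a general $g^r_d$ with $r\geq3$ on a general curve,
$\Sym^mV\to H^0(L^m)$ has maximal rank for every $m$.
Theorem \ref{main} supplies the only other multidegree
in which there is such an unconditional statement.

\begin{theorem}\label{classification}
The following conditions on $\mathbf m$ are equivalent.
\begin{itemize}
\item[(a)] For every $g$, and all $r_t\geq3$ and $d_t$ with $\rho_t\geq0$,
a general curve of genus $g$ carries series of these dimensions and degrees
for which $\mu_{\mathbf m}$ has maximal rank.
\item[(b)] Up to order, $\mathbf m$ is $(m,0,\dots,0)$ for some $m$,
or $(1,1,0,\dots,0)$.
\end{itemize}
\end{theorem}

\begin{proof}
Larson's theorem and Theorem \ref{main} show that (b) implies (a).
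If (b) fails, we may order the entries so that
$m_n\geq1$ and $m_1+\dots+m_{n-1}\geq2$.
Take $g=0$, all $r_t=3$, and $d_t=3$ for $t<n$.
There are $10$ independent quadrics in one set of variables
and $16$ independent bilinear forms in two sets, while $h^0(\cO_{\bP^1}(6))=7$.
So in every multidegree of total degree $2$ in the first $n-1$ sets of variables,
some non-zero form vanishes on the curve.
A multiple of one of these forms has multidegree $\mathbf m$,
and hence $\mu_{\mathbf m}$ is not injective.
If $d_n$ is large, its target has larger dimension than its source,
so it is not surjective either.
\end{proof}

The failure just described comes from very unequal degrees.
If each of the series is projectively normal, it does not occur,
and Theorem \ref{main} determines the whole multigraded Hilbert function.
Recall that a general $g^r_d$ with $d\leq g+r$ on a general curve is complete.

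\begin{theorem}\label{normal}
Let $V_1,\dots,V_n$ be general series on a general curve $C$,
with $r_t\geq3$ and $d_t\leq g+r_t$,
and suppose that at most one $\rho_t$ is zero.
Then $\mu_{\mathbf m}$ is surjective for every $\mathbf m$ if and only if
\begin{equation}\label{quadrics}
\binom{r_t+2}{2}\geq 2d_t+1-g\qquad\text{for } t=1,\dots,n.
\end{equation}
\end{theorem}

\begin{proof}
The inequalities are necessary, by Riemann--Roch.
Assume that they hold, and put $a_t=r_t+1$ and $\alpha_t=g-d_t+r_t$.
Then $0\leq\alpha_t\leq g/a_t$, and (\ref{quadrics}) gives
\[
\frac{(a_t-1)(a_t-2)}{2}\geq g-2\alpha_t\geq\frac{g(a_t-2)}{a_t}.
\]
Therefore
\begin{equation}\label{small}
g\leq\frac{a_t(a_t-1)}{2}\leq r_t^2.
\end{equation}
In particular $\alpha_t\leq r_t/2$, and so $d_t\geq g$.

We use induction on the total degree $|\mathbf m|=\sum m_t$.
For $|\mathbf m|\leq1$ the map is surjective because the series are complete.
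Let $|\mathbf m|=2$.
The bundle $L_t^2$ is non-special,
so $\Sym^2V_t\to H^0(L_t^2)$ is surjective by Larson's theorem and (\ref{quadrics}).
For $t\neq t'$ the bundle $L_t\otimes L_{t'}$ is non-special,
and (\ref{small}) gives
\[
a_ta_{t'}-h^0(L_t\otimes L_{t'})=r_tr_{t'}+\alpha_t+\alpha_{t'}-g\geq0.
\]
Hence $V_t\otimes V_{t'}\to H^0(L_t\otimes L_{t'})$
is surjective by Theorem \ref{main}(a).

Now let $|\mathbf m|\geq3$.
Among the indices with $m_t>0$ choose one with $d_t$ least,
and write $L_1^{m_1}\otimes\dots\otimes L_n^{m_n}=A\otimes L_t$.
By induction it suffices to show that
\[
V_t\otimes H^0(A)\longrightarrow H^0(A\otimes L_t)
\]
is surjective.
Since $V_t$ has no base points,
Green's $H^0$-lemma \cite[Theorem 4.e.1]{green} says that this holds
if the number $h=h^1(A\otimes L_t^{-1})$ is at most $a_t-2$.
The bundle $A$ is a product of at least two bundles of degree at least $d_t$,
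so $A\otimes L_t^{-1}$ has degree at least $g$,
and therefore has at least $h+1$ independent sections.
By Theorem \ref{BN}(b) and (\ref{small}),
\[
h(h+1)\leq g<a_t(a_t-1).
\]
Thus $h\leq a_t-2$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH}
E. Arbarello, M. Cornalba, P. Griffiths and J. Harris,
\emph{Geometry of Algebraic Curves, Vol. I}, Springer, 1985.

\bibitem{ACG}
E. Arbarello, M. Cornalba and P. Griffiths,
\emph{Geometry of Algebraic Curves, Vol. II}, Springer, 2011.

\bibitem{ballico}
E. Ballico,
\emph{Embeddings of general curves in projective spaces: the range of the quadrics},
Lith. Math. J. 52 (2012), 134--137.

\bibitem{beauville}
A. Beauville,
\emph{Remark on a conjecture of Mukai}, arXiv:math/0610516.

\bibitem{EHpetri}
D. Eisenbud and J. Harris,
\emph{A simpler proof of the Gieseker--Petri theorem on special divisors},
Invent. Math. 74 (1983), 269--280.

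\bibitem{EHlimit}
D. Eisenbud and J. Harris,
\emph{Limit linear series: basic theory},
Invent. Math. 85 (1986), 337--371.

\bibitem{EHmonodromy}
D. Eisenbud and J. Harris,
\emph{Irreducibility and monodromy of some families of linear series},
Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 65--87.

\bibitem{FL}
W. Fulton and R. Lazarsfeld,
\emph{On the connectedness of degeneracy loci and special divisors},
Acta Math. 146 (1981), 271--283.

\bibitem{gieseker}
D. Gieseker,
\emph{Stable curves and special divisors: Petri's conjecture},
Invent. Math. 66 (1982), 251--275.

\bibitem{green}
M. Green,
\emph{Koszul cohomology and the geometry of projective varieties},
J. Differential Geom. 19 (1984), 125--171.

\bibitem{hirschowitz}
A. Hirschowitz,
\emph{Sur la postulation g\'en\'erique des courbes rationnelles},
Acta Math. 146 (1981), 209--230.

\bibitem{JP}
D. Jensen and S. Payne,
\emph{Tropical independence II: the maximal rank conjecture for quadrics},
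Algebra Number Theory 10 (2016), 1601--1640.

\bibitem{larsonT}
E. Larson,
\emph{Interpolation for restricted tangent bundles of general curves},
Algebra Number Theory 10 (2016), 931--938.

\bibitem{larsonMRC}
E. Larson,
\emph{The maximal rank conjecture}, arXiv:1711.04906.

\bibitem{LOTZ}
F. Liu, B. Osserman, M. Teixidor i Bigas and N. Zhang,
\emph{Limit linear series and ranks of multiplication maps},
Trans. Amer. Math. Soc. 374 (2021), 367--405.

\bibitem{mumford}
D. Mumford,
\emph{Varieties defined by quadratic equations},
in: Questions on Algebraic Varieties (C.I.M.E., 1969), Cremonese, 1970, 29--100.

\bibitem{osserman}
B. Osserman,
\emph{A simple characteristic-free proof of the Brill--Noether theorem},
Bull. Braz. Math. Soc. 45 (2014), 807--818.

\bibitem{sernesi}
E. Sernesi,
\emph{On the existence of certain families of curves},
Invent. Math. 75 (1984), 25--57.

\bibitem{welters}
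G. Welters,
\emph{A theorem of Gieseker--Petri type for Prym varieties},
Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 671--683.

\end{thebibliography}

\end{document}
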